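\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\sR}{\mathsf R}
\newcommand{\sH}{\mathsf H}
\newcommand{\gG}{\Gamma}
\newcommand{\gL}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cov}{Cov}

\title[Perturbed XY models]{Absence of first order transitions\\ for perturbed XY models}
\author{Claude}
\date{Autonomous unpublished manuscript}

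\begin{document}

\begin{abstract}
We consider a finite range XY ferromagnet on $\Z^d$ with a small $O(2)$ invariant perturbation, which may be frustrated and may contain many-body terms. We prove that every translation invariant Gibbs state is a mixture of the rotations of a single pure phase, including in the critical region. In particular there is no latent heat. For $d\ge3$ we also prove that the magnetization vanishes continuously at the transition for every irreducible finite range ferromagnet, without reflection positivity, and for every even nearest neighbor potential close to the cosine, without Ginibre's inequality.
\end{abstract}

\maketitle

\section{Introduction}

The symmetry of a spin system does not determine the order of its phase transition. For plane rotators with nearest neighbor potential $\big(\frac{1+\cos\theta}{2}\big)^p$ and $p$ large, a first order transition was found numerically by Domany, Schick and Swendsen \cite{DSS} and proved by van Enter and Shlosman \cite{ES}. The value $p=1$ gives the XY model, whose transition is expected to be continuous. Universality predicts more: the transition should stay continuous when the cosine is slightly deformed, or when weak interactions of any sign are added, as long as the $O(2)$ symmetry is kept.

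The classical results on the Gibbs states of rotators rest on Ginibre's inequality \cite{Gi}. Following the work of Lebowitz \cite{Le} on the Ising model, it was shown in \cite{BFL,MMP,FP} that for ferromagnets the translation invariant states are mixtures of rotations of one state, provided that the pressure is differentiable in the temperature. This leaves out a countable set of temperatures, which might contain the critical one. For Ising ferromagnets the exceptional set is known to be empty (see \cite{Ra} and the references there), and the magnetization of the nearest neighbor model vanishes at the critical point \cite{ADS}. These results were extended to the $\varphi^4$ model in \cite{GPPS}, and continuity was recently proved for the random cluster model with $1<q<2$ \cite{WY}. All these proofs use ferromagnetic inequalities or graphical representations. Perturbations of arbitrary sign have been treated at criticality for the planar Ising model, starting from its exact solution \cite{GGM}.

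\medskip

In this paper we show that, in any dimension, each irreducible finite range XY ferromagnet has a neighborhood of $O(2)$ invariant interactions in which no first order transition occurs. The size of the neighborhood does not depend on the distance to the critical point. The proof observes the spins through a very noisy channel. The law of the observations is strictly log-supermodular, so two phases which are not related by symmetry cannot both be seen at a cost smaller than the volume.

We then exclude a jump of the magnetization in dimension $d\ge3$ for two classes of interactions. The first consists of all irreducible finite range ferromagnets, for which we replace the infrared bound by an estimate on the Dirichlet energy of the two-point function. The second consists of the nearest neighbor potentials close to the cosine. It contains the model of \cite{DSS,ES} for $p$ close to $1$. The statements are collected in Subsection \ref{subsec: results}.

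Outside these two classes we prove that there is no latent heat and that an ordered phase never coexists with a disordered one, but we do not prove that the magnetization is continuous.

\section{Notation and Results}

\subsection{The XY model and its perturbations}

The spins are unit vectors $S_x=e^{i\theta_x}=u_x+iv_x$, $x\in\Z^d$. Fix a finite symmetric set $\cN\subset\Z^d\setminus\{0\}$ which generates $\Z^d$, and let $D=|\cN|$. Two sites form a \emph{bond} if their difference lies in $\cN$. Connectedness always refers to this graph. At most $(eD)^k$ connected sets of size $k$ contain a given site.

We consider the Hamiltonians
\[
-H=\sum_{\text{bonds }\{x,y\}}J(x-y)\,S_x\cdot S_y+\sum_B\Phi_B(S),
\]
in which the inverse temperature is absorbed. The second sum runs over the finite connected sets. Each $\Phi_B$ is a continuous function of the spins in $B$, invariant under the simultaneous action of $O(2)$ on them, and the family $(\Phi_B)$ is translation covariant.

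For $b\ge1$ and $\delta<1/(eD)$, let $\cI(b,\delta)$ be the set of interactions such that
\[
1/b\le J(z)=J(-z)\le b\quad(z\in\cN),\qquad \|\Phi_B\|\le\delta^{|B|},
\]
where $\|\cdot\|$ is the supremum norm. We use the topology of the norm $\sum_z|J(z)|+\sum_{B\ni0}\|\Phi_B\|$. Every finite set lies in a connected one, so all sufficiently small finite range perturbations with these symmetries are allowed.

We write $\tau_x$ for the translations. We use the following general facts from \cite{Ge}. Every Gibbs state has a unique decomposition into extremal ones. In an extremal state, the covariance of two local functions tends to zero with their distance. Limits of Gibbs states along converging interactions are Gibbs states. The translation invariant Gibbs states are the tangents to the pressure.

Let $\nu_n$ be the Gibbs measure on the torus $\T=(\Z/n\Z)^d$, where $n$ is large and only the terms of diameter less than $n/3$ are kept. The limit points of $\nu_n$ are Gibbs states which are invariant under translations and under $O(2)$. Identify $\T$ with a box of side $n$. The interaction is absolutely summable, so the marginal of any Gibbs state $\xi$ on this box satisfies
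\begin{equation}\label{eq: surface}
\xi\le e^{o(n^d)}\,\nu_n ,
\end{equation}
uniformly in $\xi$.

Finally, $\sR\subset O(2)$ denotes the group of order four generated by the reflections $u\mapsto-u$ and $v\mapsto-v$.

\subsection{The duplicated system}\label{subsec: dup}

The following variables underlie the inequalities of Monroe \cite{Mo}, Dunlop \cite{Du} and Kunz, Pfister and Vuillermot \cite{KPV}. To a pair of spins $(S,S')$ we associate
\[
w=(w^1,w^2,w^3,w^4)=\tfrac1{\sqrt2}\,(u+u',\ u-u',\ v+v',\ v'-v).
\]
Then $|w^k|\le\sqrt2$ and
\begin{equation}\label{eq: w}
S_x\cdot S_y+S'_x\cdot S'_y=\sum_{k=1}^4w^k_xw^k_y,
\qquad
w^1w^2=w^3w^4=\frac{u^2-u'^2}{2}.
\end{equation}
We write $dw$ for the law of the variables $w_x$ when all spins are independent and uniform.

Let $\sH$ be the group of sign changes of an even number of coordinates of $w$. It is generated by the exchange of $S$ and $S'$ and by $\sR$ acting on both copies. It therefore preserves $dw$ at each site.

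A function $Y$ has \emph{character} $\chi$ if it is multiplied by $\chi(h)$ when the same $h\in\sH$ acts at all sites. It is \emph{invariant} if $\chi=1$. Every monomial in the variables $w_x^k$ has a character. It is invariant if and only if its total degrees in the four types $k=1,\dots,4$ have the same parity.

Let $\cC$ be the cone of finite sums of terms $fM$, where $M$ is a monomial and $f\ge0$ is a bounded measurable function of the absolute values $|w_x^k|$. It is closed under products, and
\begin{equation}\label{eq: cone}
\int F\,dw\ge0\qquad(F\in\cC).
\end{equation}
Indeed, by symmetry a term integrates to zero unless the four exponents have the same parity at each site. In that case it is nonnegative, because $w^1w^2w^3w^4\ge0$ by \eqref{eq: w}.

\subsection{Results and consequences}\label{subsec: results}

The first theorem describes the translation invariant states.

\begin{thm}\label{thm: states}
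For every $d$, $\cN$ and $b$ there is $\delta>0$ such that the following holds for each interaction in $\cI(b,\delta)$. There is an extremal, translation invariant Gibbs state $\mu$ such that every translation invariant Gibbs state is a mixture of rotations of $\mu$. If $\mu(S_0)=0$, then $\mu$ is the only translation invariant Gibbs state.
\end{thm}

Thus $m=|\mu(S_0)|$ is the spontaneous magnetization, and the two-point function $G(x)=\mu(S_0\cdot S_x)$ is the same in all translation invariant states.

\begin{thm}\label{thm: cont}
Let $d\ge3$ and let $\delta$ be as above. The magnetization $m$ is continuous on each of the following subsets of $\cI(b,\delta)$.
\begin{enumerate}
\item[(a)] The interactions with $\Phi=0$. For these, moreover,
\begin{equation}\label{eq: Lp}
\sum_{x\in\Z^d}|G(x)-m^2|^{\frac{2d}{d-2}}\le C(d,\cN,b).
\end{equation}
\item[(b)] When $\cN$ is the set of unit vectors, the interactions given by one even continuous function of $\theta_x-\theta_y$, the same on every bond.
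\end{enumerate}
\end{thm}

The proofs are in Sections \ref{sec: states} and \ref{sec: cont}. Here are three consequences.

\medskip\noindent
$\bullet$ {\bf Absence of latent heat.}

In $\cI(b,\delta)$ all translation invariant Gibbs states agree on rotation invariant observables. The pressure is therefore differentiable in the temperature, and in any other rotation invariant direction. This applies for instance to the XY model with weak antiferromagnetic next nearest neighbor couplings, or with a weak ring exchange of either sign.

\medskip\noindent
$\bullet$ {\bf Finite range ferromagnets.}

Let $d\ge3$ and let $J\ge0$ be any symmetric finite range coupling whose support generates $\Z^d$. Since $b$ is arbitrary, both theorems apply to $\beta J$ for all $\beta>0$. The point $\beta_c=\inf\{\beta:m(\beta)>0\}$ is positive by Dobrushin's uniqueness theorem, and finite by \cite{FSS} and Ginibre's inequality. Hence $m(\beta_c)=0$, and the translation invariant Gibbs state at $\beta_c$ is unique.

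\medskip\noindent
$\bullet$ {\bf Deformed potentials.}

Let $d\ge3$ and give each nearest neighbor bond the weight $\exp\beta(\cos\theta+W(\theta))$, with $W$ even and continuous. Fix $b$ so large that the XY model is magnetized at $\beta=b$ \cite{FSS}, and that Dobrushin's uniqueness theorem applies for $\beta\le1/b$ and $\|W\|\le1$.

If $\|W\|$ is small enough, Theorem \ref{thm: cont}(b) shows that $m$ is continuous on $(0,b]$ and positive at $b$. So $0<\beta_c<b$ and $m(\beta_c)=0$. This covers $W=\lambda\cos2\theta$ for small $\lambda$ of either sign, and the potential $\big(\frac{1+\cos\theta}2\big)^p$ for $p$ close to $1$.

\section{Proof of Theorem \ref{thm: states}}\label{sec: states}

The proof has four steps. First, a strict form of \eqref{eq: cone} survives small perturbations (Subsection \ref{subsec: ineq}). It follows that noisy observations of suitable local functions have a strictly log-supermodular law (Subsection \ref{subsec: obs}). With \eqref{eq: surface} this shows that a phase is determined, up to $\sR$, by the expectation of $u_0^2$ (Subsection \ref{subsec: compare}). Finally, this expectation can be adjusted by a rotation (Subsection \ref{subsec: concl}).

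\subsection{Correlation inequalities}\label{subsec: ineq}

On the torus, set
\[
E=\exp\Big(\sum_{\text{bonds }\{x,y\}}J(x-y)\sum_kw^k_xw^k_y\Big).
\]

\begin{defi}
Let $0<\eps<1$. A finite family of invariant real functions $h_i$ of $w$, with $h_i$ supported on a nonempty connected set $B_i\subset\T$, is \emph{$\eps$-small} if
\begin{equation}\label{eq: small}
\sum_{i:\,B_i\ni x}(e/\eps)^{|B_i|}\,\|h_i\|\le1\qquad(x\in\T).
\end{equation}
We then write $\la\cdot\ra$ for the probability measure proportional to $E\prod_i(1+h_i)\,dw$.
\end{defi}

A monomial is \emph{admissible} if each variable $w_x^k$ has exponent at most $2$ in it.

\begin{pro}\label{prop: dom}
There are $\eps>0$ and $C_0\ge1$, depending only on $D$ and $b$, such that the following holds for every $\eps$-small family. Let $\Delta\subset\T$ have connected components $\Delta_j$. Let $M_j$ be an admissible monomial and $Y_j$ a bounded real function, both supported on $\Delta_j$ and with the same character. Then $M=\prod_jM_j$ and $Y=\prod_jY_j$ satisfy
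\[
\la M\ra\ge0,\qquad |\la Y\ra|\le C_0^{|\Delta|}\,\|Y\|\,\la M\ra .
\]
\end{pro}

This is proved in Section \ref{sec: dom}.

The measure $\nu_n\otimes\nu_n$ corresponds to the invariant functions
\[
h_B=e^{\Phi_B(S)+\Phi_B(S')}-1,
\]
and $\|h_B\|\le4\delta^{|B|}$. We fix $\delta$ so small that their contribution to the sum in \eqref{eq: small} is at most $1/2$. This is the $\delta$ of Theorem \ref{thm: states}.

\begin{lem}\label{lem: corr}
We have $\nu_n(u_0u_x)\ge0$. If $g$ is a bounded local function which is odd under both $u\mapsto-u$ and $v\mapsto-v$, then
\[
|\nu_n(g\,\tau_xg)|\le C_g\,\nu_n(u_0u_x)^2,
\]
where $C_g$ does not depend on $n$ or $x$.
\end{lem}

\begin{proof}
Take $\la\cdot\ra=\nu_n\otimes\nu_n$. First, $\nu_n(u_0u_x)=\la w_0^1w_x^1\ra\ge0$. Next,
\[
(u_0u_x-u'_0u'_x)(v'_0v'_x-v_0v_x)=(w^1_0w^2_x+w^2_0w^1_x)(w^3_0w^4_x+w^4_0w^3_x)
\]
has nonnegative expectation. Hence
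\[
\nu_n(u_0u_xv_0v_x)\le\nu_n(u_0u_x)\,\nu_n(v_0v_x)=\nu_n(u_0u_x)^2 .
\]
The function $Y_0=g(S)+g(S')$ has the character of $w^1_0w^3_0$. Let $B\ni0$ be a connected set supporting $g$. Proposition \ref{prop: dom} with $\Delta=B\cup(x+B)$ gives
\begin{align*}
2|\nu_n(g\,\tau_xg)|=|\la Y_0\,\tau_xY_0\ra|&\le C\,\la w^1_0w^3_0w^1_xw^3_x\ra\\
&=\tfrac C2\big(\nu_n(u_0u_xv_0v_x)+\nu_n(u_0u_x)^2\big),
\end{align*}
with $C$ depending on $g$. The lemma follows.
\end{proof}

\subsection{Noisy observations}\label{subsec: obs}

Fix an $\sR$-invariant continuous function $g$ with $\|g\|\le1$, supported on a finite connected set $B\ni0$. For an index $i=(x,\pm)$, which we say is located at $x$, put
\[
f_i=u_x^2\pm t\,\tau_xg,\qquad t=\tfrac14\,C_0^{-2|B|}.
\]
Choose $\kappa>0$ with $10\kappa|B|(e/\eps)^{|B|}\le1/2$. Given the spins, let $\eta_i\in\{-1,1\}$ be independent variables with means $\kappa f_i$.

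For a set $I$ of indices located in $\T$, the law of $(\eta_i)_{i\in I}$ under $\nu_n$ is
\[
\bbP(\eta)=\nu_n\Big(\prod_{i\in I}\frac{1+\kappa\eta_if_i}{2}\Big)>0 .
\]
We say that two configurations $\eta,\zeta$ \emph{cross} in a cube if there are indices $i,j$ located in it with $\eta_i>\zeta_i$ and $\eta_j<\zeta_j$.

\begin{lem}\label{lem: strict}
For every $\ell$ there is $c_\ell>0$, independent of $n$ and $I$, with the following property. If $\eta$ and $\zeta$ cross in $k$ disjoint cubes of side $\ell$, then
\[
\bbP(\eta\vee\zeta)\,\bbP(\eta\wedge\zeta)\ge e^{c_\ell k}\,\bbP(\eta)\,\bbP(\zeta).
\]
\end{lem}

\begin{proof}
Fix $i\neq j$ and the values of all the other coordinates. Let $\tilde\nu$ be the probability measure proportional to $\prod_{l\ne i,j}(1+\kappa\eta_lf_l)\,\nu_n$. As a function of $(\eta_i,\eta_j)$, the probability $\bbP$ is proportional to
\[
r_{\eta_i\eta_j}=\tilde\nu\big((1+\kappa\eta_if_i)(1+\kappa\eta_jf_j)\big)\in(0,4],
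\]
and a direct computation gives
\begin{equation}\label{eq: det}
r_{++}r_{--}-r_{+-}r_{-+}=4\kappa^2\Cov_{\tilde\nu}(f_i,f_j).
\end{equation}

In $\tilde\nu\otimes\tilde\nu$, each index $l$ contributes a factor $1+h_l$, where $h_l$ is invariant and $\|h_l\|\le5\kappa$. Each site lies in at most $2|B|$ of their supports. By the choice of $\delta$ and $\kappa$, Proposition \ref{prop: dom} applies to $\la\cdot\ra=\tilde\nu\otimes\tilde\nu$.

For $i$ located at $x$ we have
\[
f_i(S)-f_i(S')=2M_i\pm tY_i,\qquad M_i=w^1_xw^2_x,\quad Y_i=\tau_xg(S)-\tau_xg(S').
\]
Here $Y_i$ has the character of $M_i$, and $\|M_i\|\le1/2$, $\|Y_i\|\le2$. Take for $\Delta$ the union of the two translates of $B$. We get
\begin{align*}
2\Cov_{\tilde\nu}(f_i,f_j)&=\big\la(2M_i\pm tY_i)(2M_j\pm tY_j)\big\ra\\
&\ge\big(4-8tC_0^{2|B|}\big)\la M_iM_j\ra=2\la M_iM_j\ra\ge0 .
\end{align*}
If $i$ and $j$ are located in the same cube of side $\ell$, apply Proposition \ref{prop: dom} again, with $Y=1$ and with $\Delta$ a shortest path between their locations. This gives $\la M_iM_j\ra\ge C_0^{-|\Delta|}$, and $|\Delta|$ is bounded in terms of $\ell$.

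By \eqref{eq: det}, all mixed second differences of $\log\bbP$ are nonnegative. Those for two indices in the same cube are at least some $c_\ell>0$. The quantity
\[
\log\bbP(\eta\vee\zeta)+\log\bbP(\eta\wedge\zeta)-\log\bbP(\eta)-\log\bbP(\zeta)
\]
telescopes into a sum of such differences, one for each pair $(i,j)$ with $\eta_i>\zeta_i$ and $\eta_j<\zeta_j$.
\end{proof}

\subsection{Comparison of two states}\label{subsec: compare}

We use the four functions theorem of Ahlswede and Daykin \cite{AD}. It states that if nonnegative functions on $\{-1,1\}^I$ satisfy $F_1(\eta)F_2(\zeta)\le F_3(\eta\vee\zeta)F_4(\eta\wedge\zeta)$ for all $\eta,\zeta$, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$. It plays here the role that cluster swapping plays for random surfaces \cite{Sh}: it prevents two phases from crossing with positive density.

\begin{pro}\label{prop: compare}
Let $(\xi,\xi')$ be a random pair of extremal Gibbs states whose law is invariant and ergodic under translations. If $\bbE\,\xi(u_0^2)=\bbE\,\xi'(u_0^2)$, then almost surely $\xi'\in\sR\,\xi$.
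\end{pro}

\begin{proof}
It is enough to show that $\xi(g)=\xi'(g)$ almost surely, for each $g$ as in Subsection \ref{subsec: obs}. Indeed, using a countable dense family of such functions, the averages of $\xi$ and of $\xi'$ over $\sR$ then coincide. The claim follows from the uniqueness of the extremal decomposition.

Suppose that this fails for some $g$, and put $d_i=\xi(f_i)-\xi'(f_i)$. The variables $d_{(0,+)}$ and $d_{(0,-)}$ are not both almost surely zero, and their sum has mean zero. By the ergodic theorem there is $a>0$ such that almost surely each of the sets
\[
P=\{i:d_i>a\},\qquad N=\{i:d_i<-a\}
\]
has density larger than $a$.

For a cube $Q$ of side $\ell$, let $P_Q$ and $N_Q$ be the parts of $P$ and $N$ located in $Q$. We say that $\eta$ \emph{fits $\xi$ in $Q$} if, for both $K=P_Q$ and $K=N_Q$,
\[
|K|\ge a\ell^d\qquad\text{and}\qquad\Big|\sum_{i\in K}\big(\eta_i-\kappa\,\xi(f_i)\big)\Big|<\tfrac12\kappa a^2\ell^d .
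\]
Fitting $\xi'$ is defined in the same way, with the same sets $P$ and $N$. If $\eta$ fits $\xi$ and $\zeta$ fits $\xi'$ in $Q$, then
\[
\sum_{i\in P_Q}(\eta_i-\zeta_i)>0>\sum_{i\in N_Q}(\eta_i-\zeta_i),
\]
so $\eta$ and $\zeta$ cross in $Q$.

Sample the spins from $\xi$, and then sample $\eta$. Given $(\xi,\xi')$, the variance of $\sum_{i\in K}\eta_i$ is at most
\[
2\ell^d+\sum_{i,j\text{ located in }Q}|\Cov_\xi(f_i,f_j)|.
\]
The expectation of this bound is $o(\ell^{2d})$, by extremality, stationarity and dominated convergence. We can therefore fix $\ell$ so that $\eta$ fits $\xi$ in a given cube with averaged probability at least $0.99$, and so that the same holds for $\xi'$.

For large $n$, choose $k\ge\frac12(n/\ell)^d$ disjoint cubes $Q$ of side $\ell$ such that each $Q+B$ lies in the box identified with $\T$. Let $I$ be the set of indices located in them. Let $\cA$, respectively $\cA'$, be the set of configurations which fit $\xi$, respectively $\xi'$, in at least $2k/3$ of the cubes.

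By Markov's inequality there is a realization of $(\xi,\xi')$ for which $\cA$ has probability at least $1/2$ under $\xi$ and $\cA'$ has probability at least $1/2$ under $\xi'$. Fix it. By \eqref{eq: surface},
\[
\bbP(\cA)\,\bbP(\cA')\ge e^{-o(n^d)}.
\]
On the other hand, any $\eta\in\cA$ and $\zeta\in\cA'$ cross in at least $k/3$ cubes. By Lemma \ref{lem: strict}, the four functions theorem applies with
\[
F_1=e^{c_\ell k/3}\,\bbP\,1_{\cA},\qquad F_2=\bbP\,1_{\cA'},\qquad F_3=F_4=\bbP .
\]
It gives $\bbP(\cA)\bbP(\cA')\le e^{-c_\ell k/3}$, a contradiction for large $n$.
\end{proof}

\subsection{Conclusion}\label{subsec: concl}

The extremal decomposition of a translation invariant Gibbs state is a translation invariant law on extremal states. Let $\xi$ be distributed according to one of its ergodic components. Proposition \ref{prop: compare}, applied to $(\xi,\tau_x\xi)$, shows that almost surely all translates of $\xi$ lie in $\sR\xi$. In particular $\xi$ is periodic. So every translation invariant Gibbs state is a mixture of periodic extremal ones.

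For a pair of periodic extremal states, the uniform measure on their joint translates is ergodic. Proposition \ref{prop: compare} therefore gives, for every periodic extremal state $\mu$,
\begin{equation}\label{eq: shift}
\tau_x\mu\in\sR\mu\qquad(x\in\Z^d).
\end{equation}
This holds for all rotations of $\mu$ as well. Hence the complex number $q(\mu)=\mu(e^{2i\theta_x})$ does not depend on $x$. Since $2u^2=1+\cos2\theta$, the proposition also gives, for periodic extremal states,
\begin{equation}\label{eq: orbit}
\re q(\mu_1)=\re q(\mu_2)\quad\Longrightarrow\quad\mu_2\in\sR\mu_1 .
\end{equation}

Any such state can be rotated so that $\re q=0$. Thus the periodic extremal states form a single $O(2)$ orbit. Let $\mu$ be one of them. Its average $\bar\nu$ over $O(2)$ is the only Gibbs state invariant under both translations and $O(2)$. Consequently $\nu_n\to\bar\nu$, and Lemma \ref{lem: corr} holds for $\bar\nu$. Note that $\mu(S_0\cdot S_x)=2\bar\nu(u_0u_x)$.

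If $q(\mu)=0$, then by \eqref{eq: orbit} the rotations of $\mu$ form a finite set. This set is connected, so
\begin{equation}\label{eq: qzero}
q(\mu)=0\quad\Longrightarrow\quad\mu\text{ is rotation invariant}.
\end{equation}
There are now two cases.

\medskip\noindent
{\it Case $\mu(S_0)=0$.}

By extremality, $\bar\nu(u_0u_x)\to0$ as $|x|\to\infty$. Also
\[
\bar\nu(u_0v_0u_xv_x)=\tfrac18\,\mu\big(\cos2(\theta_0-\theta_x)\big)\longrightarrow\tfrac18|q(\mu)|^2 .
\]
Lemma \ref{lem: corr} with $g=u_0v_0$ gives $q(\mu)=0$, so $\mu$ is rotation invariant.

Next let $g=\sin\sum_ya_y\theta_y$, with finitely many nonzero integers $a_y$ whose sum is zero. Lemma \ref{lem: corr} gives $\mu(g\,\tau_xg)=\bar\nu(g\,\tau_xg)\to0$. Letting $x$ run over the periods of $\mu$, we get $\mu(g)=0$. Hence $\mu$ is also invariant under reflections, and $\mu=\bar\nu$. It is then the only translation invariant Gibbs state.

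\medskip\noindent
{\it Case $\mu(S_0)\neq0$.}

Applying \eqref{eq: shift} to all rotations of $\mu$ shows that $\mu(S_x)=\pm\mu(S_0)$. The sign is periodic in $x$. It must be $+$, because $\mu$ is extremal and $\mu(S_0\cdot S_x)\ge0$.

Rotate $\mu$ so that its magnetization lies on neither axis. The identity is then the only element of $\sR$ which fixes the magnetization. So \eqref{eq: shift} shows that $\mu$ is translation invariant.

By \eqref{eq: qzero}, $q(\mu)\ne0$. Rotate $\mu$ so that $q(\mu)$ is not real. Let $\mu'$ be the image of $\mu$ under a reflection chosen so that $q(\mu')=q(\mu)$. By \eqref{eq: orbit}, $\mu'\in\sR\mu$. The two reflections in $\sR$ replace $q$ by its conjugate, so $\mu'$ is either $\mu$ or its rotation by $\pi$. The $O(2)$ orbit of $\mu$ therefore consists of its rotations. \qed

\section{Proof of Theorem \ref{thm: cont}}\label{sec: cont}

By uniqueness and compactness, $\bar\nu$ depends continuously on the interaction in $\cI(b,\delta)$. So does
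\[
G_\ell=\ell^{-2d}\sum_{x,y\in\{1,\dots,\ell\}^d}G(x-y).
\]
Since $\mu$ is extremal and translation invariant, $G(x)\to m^2$ as $|x|\to\infty$. It is enough to show that $G_\ell\to m^2$ uniformly on each of the two classes.

\subsection{Ferromagnetic pair interactions}

We apply a diamagnetic inequality, in the spirit of \cite{BFS}, to a twist which mixes two independent copies of the system. Let $\Phi=0$ and $\la\cdot\ra=\nu_n\otimes\nu_n$. Put
\[
X=\frac{S+S'}{\sqrt2},\qquad X'=\frac{S-S'}{i\sqrt2},
\]
so that $S_x\cdot S_y+S'_x\cdot S'_y=\re(X_x\bar X_y+X'_x\bar X'_y)$.

As in \cite{Gi}, write two independent uniform spins as $S=e^{i(\phi+\psi)}$ and $S'=e^{i(\phi-\psi)}$, with $\phi,\psi$ independent and uniform. Then
\[
X=\sqrt2\,e^{i\phi}\cos\psi,\qquad X'=\sqrt2\,e^{i\phi}\sin\psi .
\]
Hence every monomial in $X,\bar X,X',\bar X'$ has a nonnegative mean under the uniform measure.

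Fix $z\in\cN$. Let $Z(\alpha)$ be the partition function of the two copies when the term of each bond $\{x,x+z\}$ is replaced by
\[
J(z)\,\re\big(e^{i\alpha}X_x\bar X_{x+z}+e^{-i\alpha}X'_x\bar X'_{x+z}\big).
\]
Expanding the exponentials shows that $Z$ has nonnegative Fourier coefficients. Thus $Z(\alpha)\le Z(0)$, and $Z''(0)\le0$. This reads
\[
J(z)^2\la\mathcal J^2\ra\le J(z)\sum_x\la S_x\cdot S_{x+z}+S'_x\cdot S'_{x+z}\ra\le2J(z)\,n^d,
\]
where
\[
\mathcal J=\sum_x\im\big(X_x\bar X_{x+z}-X'_x\bar X'_{x+z}\big)=\im\sum_xS_x\big(\bar S'_{x+z}-\bar S'_{x-z}\big).
\]

The copies are independent and each is rotation invariant. Writing $G^n(x)=\nu_n(S_0\cdot S_x)$, we obtain
\begin{align*}
\la\mathcal J^2\ra&=\frac{n^d}2\sum_xG^n(x)\big(2G^n(x)-G^n(x+2z)-G^n(x-2z)\big)\\
&=\frac{n^d}2\sum_x\big(G^n(x+2z)-G^n(x)\big)^2 .
\end{align*}
Letting $n\to\infty$, Fatou's lemma gives
\begin{equation}\label{eq: energy}
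\sum_{x\in\Z^d}\big(G(x+2z)-G(x)\big)^2\le\frac4{J(z)}\le4b\qquad(z\in\cN).
\end{equation}

For $d\ge3$ and $F:\Z^d\to\mathbb R$ vanishing at infinity, the Sobolev inequality \cite{VSC} states that
\[
\|F\|_{2d/(d-2)}^2\le C(d,\cN)\sum_{z\in\cN}\sum_x\big(F(x+z)-F(x)\big)^2 .
\]
Apply it to $F(x)=G(y+2x)-m^2$ for each $y\in\{0,1\}^d$. With \eqref{eq: energy} this proves \eqref{eq: Lp}. H\"older's inequality then gives $|G_\ell-m^2|\le C\ell^{-(d-2)/2}$, uniformly on the class (a).

\subsection{Nearest neighbor potentials}

For the class (b) we use reflections through planes of sites, which require no sign condition on the potential. Combining the spectral representations along the axes and the diagonals is an idea used for the Ising model in \cite{ADC}.

Let $\omega$ be one of the vectors $e_i$ or $e_i-e_j$ with $i\ne j$, and let $L=\omega^\perp\cap\Z^d$. Consider the torus $\Z^d/2n(L\oplus\Z\omega)$. The reflection in $\omega^\perp$ fixes two planes of sites pointwise, and these planes separate the torus into two halves. By the Markov property and symmetry, the Gibbs measure on this torus is reflection positive. These measures converge to $\bar\nu$, by its uniqueness, so $\bar\nu$ is reflection positive.

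The translation by $\omega$ therefore acts as a self-adjoint contraction on the associated Hilbert space. For every finite sum $F=\sum_{y\in L}c_yu_y$ there is a positive measure $\rho_F$ on $[-1,1]$ such that
\[
\bar\nu\big(\bar F\,\tau_{l\omega}F\big)=\int\lambda^{|l|}\,\rho_F(d\lambda)\qquad(l\in\Z).
\]

Write $G(x)=\int e^{ik\cdot x}\sigma(dk)$, where $\sigma$ is a probability measure on $(\mathbb R/2\pi\Z)^d$. Then $\sigma(\{0\})=m^2$. By the last display, the image of $|\sum_yc_ye^{ik\cdot y}|^2\sigma(dk)$ under $k\mapsto k\cdot\omega$ is a mixture of atoms at $0$ and $\pi$ and of Poisson kernels
\[
P_\lambda(\theta)=\frac{1-\lambda^2}{|1-\lambda e^{i\theta}|^2}.
\]
These kernels satisfy $P_\lambda(\theta)\sin^2\theta\le4P_\lambda(\theta')$ for all $\theta$ and $\theta'$.

Let $A$ be a Borel set which is $\pi$-periodic in each coordinate, and on which $|\sin(k\cdot\omega)|\ge s>0$. We claim that
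\begin{equation}\label{eq: harnack}
\sigma(A)\le4s^{-2}\,\sigma(A+t\omega)\qquad(t\in\mathbb R).
\end{equation}
Use the coordinates $(e^{ik\cdot y})_{y\in L}$ and $e^{ik\cdot\omega}$. The translation by $t\omega$ changes only the last one. The weights $|\sum_yc_ye^{ik\cdot y}|^2$ are dense among the nonnegative continuous functions of the others. So the inequality holds for product sets, and hence for all sets which are measurable in these coordinates. Since $2\Z^d\subset L\oplus\Z\omega$, the set $A$ is of this kind.

Let $c=1/(2d+6)$ and $r\le c$, and take
\[
A=\{k:\ r/2<|k_1|\le r,\ |k|_\infty\le r\}+\pi\Z^d .
\]
Apply \eqref{eq: harnack} first with $\omega=e_1$ and $|t_1-\pi/2|\le c$. Then apply it successively with $\omega=e_1-e_j$ and $|t_j|\le c$, for $j=2,\dots,d$. In these later steps $k_1-k_j$ stays within $1/2$ of $\pi/2$ modulo $\pi$, so we may take $s=1/2$. Hence
\[
\sigma(A)\le Cr^{-2}\,\sigma\Big(A+t_1e_1+\sum_{j\ge2}t_j(e_1-e_j)\Big).
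\]

Averaging over $(t_1,\dots,t_d)$ bounds the right side by $Cr^{-2}$ times the Lebesgue measure of $A$, that is, by $Cr^{d-2}$. Sum over the coordinate directions and over dyadic values of $r$. For $d\ge3$ we get
\[
\sigma\{0<|k|_\infty\le r\}\le Cr^{d-2},
\]
where $C$ depends only on $d$. Therefore
\[
0\le G_\ell-m^2\le Cr^{d-2}+C(r\ell)^{-2}.
\]
Taking $r=\ell^{-1/2}$ gives the required uniform convergence. \qed

\section{Proof of Proposition \ref{prop: dom}}\label{sec: dom}

A factor $1+h_i$ need not lie in $\cC$. We first show that an isolated small factor becomes harmless once the spins in its support are integrated out. We then write $\prod_i(1+h_i)$ as a positive combination of products of isolated small factors.

For $\gG\subset\T$, let $\gG^+$ be the union of $\gG$ and its neighbors, so that $|\gG^+|\le(D+1)|\gG|$. Two sets are \emph{separated} if they are disjoint and no bond joins them.

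\subsection{Integration over a connected set}

Let $\gG$ be connected. Let $E_\gG$ be the part of $E$ which comes from the bonds inside $\gG$, and $E_{\partial\gG}$ the part which comes from the bonds with exactly one endpoint in $\gG$. For $Y$ supported on $\gG$, define a function of the variables outside $\gG$ by
\[
[Y]_\gG=\int Y\,E_\gG\,E_{\partial\gG}\prod_{x\in\gG}dw_x .
\]

\begin{lem}\label{lem: local}
There is $K=K(D,b)\ge1$ with the following property. If $M$ is an admissible monomial on a connected set $\gG$, and $Y$ is a bounded real function on $\gG$ with the same character, then
\[
K^{|\gG|}\,\|Y\|\,[M]_\gG\pm[Y]_\gG\in\cC,\qquad [M]_\gG\in\cC .
\]
\end{lem}

\begin{proof}
For $s=J(x-y)w^k_xw^k_y$, write
\begin{equation}\label{eq: cosh}
e^s=\cosh s+s\,\frac{\sinh s}s .
\end{equation}
Both $\cosh s$ and $(\sinh s)/s$ are functions of the absolute values, and they lie in $[1,e^{2b}]$. In particular $e^s-1$ and $e^s-s$ belong to $\cC$.

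Expand $E_{\partial\gG}$ by \eqref{eq: cosh}. The terms are indexed by the sets $A$ of pairs (boundary bond, type), and
\[
[Y]_\gG=\sum_AJ_A\,M_A^{\rm out}\,I_A(Y),\qquad
I_A(Y)=\int Y\,M_A^{\rm in}\,f_A\,E_\gG\prod_{x\in\gG}dw_x .
\]
Here $J_A>0$ is a constant, and $M_A^{\rm in}$, $M_A^{\rm out}$ are monomials in the variables inside and outside $\gG$. The function $f_A$ depends only on absolute values, and $1\le f_A\le e^{8bD|\gG|}$. Thus $I_A(Y)$ depends only on the absolute values outside $\gG$. It suffices to show, pointwise, that $I_A(M)\ge0$ and
\begin{equation}\label{eq: IA}
|I_A(Y)|\le K^{|\gG|}\,\|Y\|\,I_A(M).
\end{equation}

If $MM_A^{\rm in}$ is not invariant, let $\sH$ act on all the sites of $\gG$ at once. This shows that $I_A(Y)=I_A(M)=0$.

Suppose now that $MM_A^{\rm in}$ is invariant. Choose a rooted spanning tree of $\gG$. For each type $k$, working from the leaves to the root, choose a set $T_k$ of tree bonds such that in
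\[
M'=M\,M_A^{\rm in}\prod_{k=1}^4\ \prod_{\{x,y\}\in T_k}w^k_xw^k_y
\]
all exponents away from the root are even. Since $M'$ is invariant, the four exponents at the root have the same parity.

So $M'$ is a product of nonnegative one-site monomials, with exponents at most $D+2$. There are finitely many such monomials, and each has a positive integral. The function $f_AE_\gG$ exceeds $\prod_k\prod_{T_k}J(x-y)w_x^kw_y^k$ by an element of $\cC$. By \eqref{eq: cone},
\[
I_A(M)\ge b^{-4|\gG|}\int M'\,dw\ge c^{|\gG|},
\]
with $c=c(D,b)>0$. Since $|I_A(Y)|\le C(D,b)^{|\gG|}\|Y\|$, this proves \eqref{eq: IA}.
\end{proof}

\subsection{Decomposition of the perturbation}

Let $\gamma=1/(16K)$. For $\gL\subset\T$, let $\cK(\gL)$ be the cone generated by the products $\prod_j(1+g_j)$ of the following form. The function $g_j$ is invariant and supported on a connected set $\gG_j\subset\gL$, the sets $\gG_j$ are pairwise separated, and $\|g_j\|\le\gamma^{|\gG_j|}$. The empty product is allowed.

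An admissible monomial $M$ on $\gG_j$ satisfies $\|M\|\le16^{|\gG_j|}$. Lemma \ref{lem: local} with $Y=Mg_j$ therefore gives
\begin{equation}\label{eq: harmless}
[M(1+g_j)]_{\gG_j}\in\cC .
\end{equation}

Choose $p=p(D)\in(0,1)$ such that the sum of $p^{|\gG|}$ over the connected sets containing a given site is at most $1/2$. Set
\[
\eps=p\,\gamma\,2^{-(D+1)} .
\]
Let $(h_i)$ be $\eps$-small. For $A\subset\T$, let $\Psi_A$ be the sum of $\prod_{i\in I}h_i$ over the sets of indices $I$ with $\bigcup_{i\in I}B_i=A$. This function is invariant and factorizes over the components of $A$. By \eqref{eq: small},
\[
\|\Psi_A\|\le(\eps/e)^{|A|}\prod_{i:\,B_i\subset A}\big(1+(e/\eps)^{|B_i|}\|h_i\|\big)\le\eps^{|A|}.
\]
Put $\Xi_\gL=\sum_{A\subset\gL}\Psi_A$, so that $\Xi_\T=\prod_i(1+h_i)$.

The next lemma is the inductive argument of Gruber and Kunz \cite{GK} and Dobrushin \cite{Do} for polymer models, with the positive numbers replaced by the cones $\cK(\gL)$. A decomposition of this kind, into products of nearly trivial factors with disjoint supports, was obtained for high temperature quantum Gibbs states in \cite{BLMT}.

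\begin{lem}\label{lem: split}
For all $\gL,A\subset\T$, both $\Xi_\gL$ and $\Xi_\gL-2^{-|A|}\,\Xi_{\gL\setminus A}$ belong to $\cK(\gL)$.
\end{lem}

\begin{proof}
We use induction on $|\gL|$, starting from $\Xi_\emptyset=1$. It is enough to show that $\Xi_\gL-\frac12\Xi_{\gL\setminus\{x\}}\in\cK(\gL)$ for each $x\in\gL$. Isolating the component of $x$ gives
\[
\Xi_\gL=\Xi_{\gL\setminus\{x\}}+\sum_\gG\Psi_\gG\,\Xi_{\gL\setminus\gG^+},
\]
where $\gG$ runs over the connected subsets of $\gL$ containing $x$. Hence
\begin{align*}
\Xi_\gL-\tfrac12\Xi_{\gL\setminus\{x\}}
={}&\Big(\tfrac12-\sum_\gG p^{|\gG|}\Big)\Xi_{\gL\setminus\{x\}}
+\sum_\gG p^{|\gG|}\big(\Xi_{\gL\setminus\{x\}}-2^{-|\gG^+|}\,\Xi_{\gL\setminus\gG^+}\big)\\
&+\sum_\gG\big(p^{|\gG|}2^{-|\gG^+|}+\Psi_\gG\big)\,\Xi_{\gL\setminus\gG^+}.
\end{align*}
The terms on the first line lie in $\cK(\gL)$ by the induction hypothesis. On the second line, the choice of $\eps$ makes each bracket a positive multiple of some $1+g$ with $\|g\|\le\gamma^{|\gG|}$. It multiplies an element of $\cK(\gL\setminus\gG^+)$, whose sets are separated from $\gG$. So these terms lie in $\cK(\gL)$ too.
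\end{proof}

\subsection{Conclusion}

Let $M$ be admissible, and let $\prod_j(1+g_j)$ be a generator of $\cK(\T)$. In $M\prod_j(1+g_j)\,E$, integrate first over the sets $\gG_j$. They are separated, so this integral factorizes. By \eqref{eq: harmless} the result lies in $\cC$, and its integral is nonnegative by \eqref{eq: cone}. Lemma \ref{lem: split} now gives, for every $A\subset\T$,
\begin{equation}\label{eq: remove}
0\le\int M\,\Xi_{\T\setminus A}\,E\,dw\le2^{|A|}\int M\,\Xi_\T\,E\,dw .
\end{equation}
In particular $\la M\ra\ge0$.

To estimate $\la Y\ra$, isolate the components which meet $\Delta^+$:
\[
\Xi_\T=\sum_A\Psi_A\,\Xi_{\T\setminus U^+},\qquad U=\Delta\cup A .
\]
The sum runs over the sets $A$, possibly empty, all of whose components meet $\Delta^+$.

The function $Y\Psi_A$ factorizes over the components of $U$. Each factor has the character of the corresponding factor of $M$, so Lemma \ref{lem: local} applies on each component. These bounds can be multiplied: if $a\pm y$ and $a'\pm y'$ lie in $\cC$, then so does
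\[
aa'\pm yy'=\tfrac12\big((a+y)(a'\pm y')+(a-y)(a'\mp y')\big).
\]
Moreover $\Xi_{\T\setminus U^+}$ lies in $\cK(\T\setminus U^+)$. Its sets $\gG_j$ are separated from $U$, and they can be integrated by \eqref{eq: harmless}. Using \eqref{eq: cone} and then \eqref{eq: remove}, we obtain
\begin{align*}
\Big|\int Y\Psi_A\,\Xi_{\T\setminus U^+}E\,dw\Big|
&\le K^{|U|}\eps^{|A|}\,\|Y\|\int M\,\Xi_{\T\setminus U^+}E\,dw\\
&\le\big(2^{D+1}K\big)^{|\Delta|}\,p^{|A|}\,\|Y\|\int M\,\Xi_\T\,E\,dw .
\end{align*}
Finally, $\sum_Ap^{|A|}\le e^{|\Delta^+|/2}$ by the choice of $p$. The proposition follows with $C_0=2^{D+1}e^{(D+1)/2}K$. \qed

\end{document}
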